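# Least-squares phase retrieval at optimal sampling rates: benign landscapes and uniform stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on recovering $x_0\in\mathbb C^n$ from noisy intensity measurements.

1. A single draw of $O(\log n)$ random diffraction masks recovers all signals, with a dimension-free stability constant.
2. For a fixed signal and $O(\log n)$ masks, the ordinary least-squares loss has no spurious second-order critical points. With $O(\log^6 n)$ masks this holds for all signals simultaneously.
3. For complex Gaussian measurements the same holds, for all signals, with $m=O(n)$. The real analogue is false.

Under arbitrary noise, every second-order critical point satisfies the optimal error bound. The main new tool is an entropy inequality for mask entries revealed in an order that depends on the masks.

## 1. Introduction

### 1.1 Setting

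Let $n\ge2$ and let $A\in\mathbb C^{m\times n}$ have rows $a_j^*$. Operations on vectors in $\mathbb C^m$ are entrywise. We write
$$\langle z\rangle=\frac1m\sum_j z_j,\qquad \|z\|_{L^p}=\langle|z|^p\rangle^{1/p},\qquad \mathcal A(H)=(a_j^*Ha_j)_j .$$
The Euclidean and operator norms are $\|\cdot\|$, the nuclear norm is $\|\cdot\|_*$, and $A_J$ is the submatrix with rows in $J$.

We observe $b=|Ax_0|^2+\eta$, where $\eta\in\mathbb R^m$ is arbitrary and may depend on $A$. The least-squares loss is
$$f(x)=\tfrac14\big\langle(|Ax|^2-b)^2\big\rangle .$$
Derivatives are taken on $\mathbb C^n=\mathbb R^{2n}$. A *second-order critical point* is a point where $\nabla f=0$ and $\nabla^2f\succeq0$. We study two models.

**Gaussian model.** The entries of $A$ are independent standard complex Gaussians.

**Coded diffraction patterns (CDP).** Here $m=nL$ and
$$(Ax)_{\ell k}=\sum_{t=1}^nF_{kt}\,d_\ell(t)\,x_t,\qquad \ell\in[L],\ k\in[n].$$
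The matrix $F$ is any $n\times n$ matrix with $|F_{kt}|=1$ and $F^*F=nI$, for example a discrete Fourier transform in any dimension. The mask entries $d_\ell(t)$ are independent with a common law $\mu$. As in [CLS], $\mu$ is symmetric and
$$|d|\le M,\qquad \mathbb Ed^2=0,\qquad\mathbb E|d|^2=1,\qquad \mathbb E|d|^4=2 .$$
The octanary masks of [CLS] are the standard example. Constants $C,c>0$ depend only on $M$ unless stated otherwise.

### 1.2 Previous results

For the Gaussian model with $m\ge Cn$, Huang and Xu [HX] proved that every *global* minimizer $x$ of $f$ satisfies
$$\operatorname{dist}(x,x_0):=\min_{\theta}\|x-e^{\mathrm i\theta}x_0\|\le C\min\Big\{\|\eta\|_{L^2}^{1/2},\ \frac{\|\eta\|_{L^2}}{\|x_0\|}\Big\}.\tag{1}$$
They asked for guarantees for gradient descent under noise, and for sharp bounds for Fourier measurements.

*Recovery from CDP.* For a fixed signal, the convex program PhaseLift is exact with $O(\log^4n)$ masks [CLS]. This was improved to $O(\log^2n)$ in [GKK] and to $O(\log n)$ by Huang and Li [HL], who list simultaneous recovery of all signals as an open problem. (Specially designed, correlated masks were treated in [BCM].) Soltanolkotabi [So] conjectured an error of order $\|\eta\|_{L^2}$ under noise; see also [HWZ]. The best known bound, due to Cai, Jin, Wu and Xia [CJWX], is $C\log^2(2n)\,\|\eta\|_{L^2}$ for a fixed signal.

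*The CDP landscape.* To my knowledge, no global landscape theorem was known for $f$. In [CJWX] a benign landscape is proved after replacing $x$ by an $n\times r$ matrix with $r\ge C\log^5n$.

*The Gaussian landscape.* Sun, Qu and Wright [SQW] proved that the noiseless landscape is benign for a fixed signal when $m\ge Cn\log^3n$. They suggested that $O(n\log n)$ or even $O(n)$ should suffice. Cai, Huang, Li and Wang [CHLW] reached $O(n\log n)$. Liu, Wang and Wu [LWW] showed, in the real case, that local convexity and one-point convexity fail when $m=o(n\log n)$. McRae [Mc] reached $m=O(n)$ using $n\times r$ factors with $r$ of order $\log n$.

### 1.3 New results

**Theorem 1 (uniform stability).** *In the CDP model with $L\ge C\log n$, with probability at least $1-e^{-cL}$,*
$$c\,\|X-x_0x_0^*\|_*\le\|\mathcal A(X-x_0x_0^*)\|_{L^1}\le2\,\|X-x_0x_0^*\|_*$$
*for all $x_0\in\mathbb C^n$ and all $X\succeq0$.*

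Thus, for $p=1,2$, any $X\succeq0$ with $\|\mathcal A(X)-b\|_{L^p}\le\|\eta\|_{L^p}$ satisfies $\|X-x_0x_0^*\|_*\le C\|\eta\|_{L^p}$. This covers PhaseLift and the global minimizers of $f$. It gives uniform recovery and the conjectured noise bound.

The next definition is a quantitative form of a benign landscape that allows for noise.

**Definition.** $A$ is *$K$-benign at $x_0\ne0$* if, for every $\eta\in\mathbb R^m$ and every $x$ with $\nabla^2f(x)\succeq-K^{-1}\|x_0\|^2I$,
$$\|xx^*-x_0x_0^*\|_F\le K\Big(\|\eta\|_{L^2}+\frac{\|\nabla f(x)\|}{\|x_0\|}\Big).\tag{2}$$

**Theorem 2 (CDP landscape).** *There is $K=K(M)$ such that:*

*(a) If $x_0\neq0$ is fixed and $L\ge C\log n$, then $A$ is $K$-benign at $x_0$ with probability at least $1-e^{-cL}$.*

*(b) If $L\ge C\log^6n$, then with probability at least $1-C/n$, $A$ is $K$-benign at every $x_0\ne0$.*

**Theorem 3 (Gaussian landscape).** *There are absolute constants $K,C,c$ such that, in the Gaussian model with $m\ge Cn$, with probability at least $1-Ce^{-cn}$, $A$ is $K$-benign at every $x_0\ne0$.*

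**Proposition 4 (failure over $\mathbb R$).** *Let $A$ be real Gaussian, let $x_0\in\mathbb R^n$ be a fixed unit vector, and let $\eta=0$. If $Cn\le m\le\frac1{10}n\log n$, then with probability tending to one, $f:\mathbb R^n\to\mathbb R$ has a local minimizer that is not global.*

Together with [CHLW], this answers the question of [SQW]: the required number of measurements has order $n$ over $\mathbb C$ and order $n\log n$ over $\mathbb R$.

**Consequences.** We have
$$2\|xx^*-x_0x_0^*\|_F^2\ge(\|x\|^2+\|x_0\|^2)^2-4|x^*x_0|^2\ge\operatorname{dist}(x,x_0)^2\max\{\operatorname{dist}(x,x_0)^2,\|x_0\|^2\}.$$
So (2) gives (1) at *every second-order critical point*. In these theorems $f$ is a coercive polynomial. Start gradient descent from a random point with a density on a bounded set, and use a small enough constant step. By the Łojasiewicz inequality and [Le], it converges almost surely to a second-order critical point. Its limit therefore satisfies (1). This answers both questions of [HX], the second for masked Fourier measurements.

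**Optimality.** The order $\log n$ in Theorems 1 and 2(a) is necessary (compare [GKK, Lemma 19]). For octanary masks $|d|$ takes two values. If $L\le c\log n$, then with high probability some $t\ne1$ has $|d_\ell(t)|=|d_\ell(1)|$ for all $\ell$. The signals $e_1$ and $e_t$ then give identical data.

The noise term in (2) is also sharp. For $\eta=\lambda|Ax_0|^2$ with $\lambda>0$, the minimizer $\sqrt{1+\lambda}\,x_0$ has error $\lambda\|x_0\|^2$, while $\mathbb E\|\eta\|_{L^2}^2=2\lambda^2\|x_0\|^4$. We do not claim that the exponent 6 in Theorem 2(b) is optimal.

### 1.4 Method

The first idea handles vectors that depend on the masks. We reveal the coordinates of such a vector in decreasing order of size. Each coordinate discloses only $O(\log n)$ bits, which are shared among $L$ masks. A typical mask therefore still looks random, and its Fourier coefficients are close to martingales with Gaussian fourth moments.

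This argument draws on Marton's coupling method [Ma] and on information bounds for adaptive selection [RZ, AAV]. Cherapanamjeri and Nelson [CN] proved a related uniform law, by another method, for polylogarithmically many Gaussian masks.

The second idea handles the few very large measurements that destroy local convexity. We test the Hessian only in directions that rotate the phases of these measurements, as in phase synchronization [Bo]. Such rotations do not exist over $\mathbb R$.

## 2. An entropy inequality

This section concerns the CDP model. For $0<\delta\le1/4$, let $\mathcal U_\delta$ be the finite set of $n\times2$ matrices $U$ with $\|U\|\le1$ and entries in $\delta n^{-1/2}(\mathbb Z+\mathrm i\mathbb Z)$. Every $U$ with $\|U\|\le1$ lies within operator-norm distance $2\delta$ of $\mathcal U_\delta$: round the entries of $(1-\delta)U$.

Let $\mathcal X$ be the set of possible pairs (row index, row) of matrices in $\mathcal U_\delta$. Then $|\mathcal X|\le81n^3\delta^{-4}$.

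Let $\mathcal B$ be an event of probability $p>0$, and put $\mathbb Q=\mathbb P(\cdot\mid\mathcal B)$. Let $U\in\mathcal U_\delta$ be *any* measurable function of the masks. List its rows in decreasing order of norm, breaking ties by index. Let $t_i$ be the index of the $i$th row, and let $c_i\in\mathbb C^2$ be its transpose. Put
$$\omega_i=(t_i,c_i),\qquad w_i=|c_i|^2,\qquad \xi_{\ell i}=d_\ell(t_i),\qquad \xi_i=(\xi_{\ell i})_{\ell\in[L]} .$$
Then $1\ge w_1\ge\dots\ge w_n$ and $\sum w_i\le2$. Row $(\ell,k)$ of $AU$, transposed, is
$$z_{\ell k}=\sum_iF_{kt_i}\,\xi_{\ell i}\,c_i.\tag{3}$$

Let $\mathcal F_i$ be generated by $\omega_1,\xi_1,\dots,\omega_{i-1},\xi_{i-1},\omega_i$. Let $\nu_i$ be the conditional law of $\xi_i$ given $\mathcal F_i$ under $\mathbb Q$. Let $\tau_{\ell i}$ be the total variation distance between $\mu$ and the $\ell$th marginal of $\nu_i$.

**Lemma 5.**
$$\mathbb E_{\mathbb Q}\,\frac1L\sum_{\ell,i}w_i\tau_{\ell i}^2\le\Delta:=\frac{\log(e|\mathcal X|/p)}{L}.$$

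*Proof.* Let $\Lambda_i$ be the density of $(\omega_1,\xi_1,\dots,\omega_i,\xi_i)$ under $\mathbb Q$ with respect to $(\mathrm{Unif}(\mathcal X)\otimes\mu^{\otimes L})^{\otimes i}$, and put $\Lambda_0=1$.

A possible value $o$ of $(\omega_1,\dots,\omega_i)$ specifies $i$ distinct coordinates. Under $\mathbb P$, the mask entries at these fixed coordinates have law $\mu^{\otimes Li}$. Hence, for every Borel set $E$,
$$\mathbb Q\big((\omega_1,\dots,\omega_i)=o,\ (\xi_1,\dots,\xi_i)\in E\big)\le p^{-1}\mu^{\otimes Li}(E).$$
So $\Lambda_i\le|\mathcal X|^i/p$ almost surely. With $w_{n+1}=0$, summation by parts gives the pointwise bound
$$\sum_iw_i\log\frac{\Lambda_i}{\Lambda_{i-1}}=\sum_i(w_i-w_{i+1})\log\Lambda_i\le2\log|\mathcal X|+\log\frac1p.\tag{4}$$

Let $\pi_i$ be the conditional mass function of $\omega_i$ given the first $i-1$ pairs $(\omega_j,\xi_j)$. Then
$$\frac{\Lambda_i}{\Lambda_{i-1}}=|\mathcal X|\pi_i(\omega_i)\cdot\frac{d\nu_i}{d\mu^{\otimes L}}(\xi_i).$$
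Since $y\log(1/y)\le1/e$, the negative part of $\log(|\mathcal X|\pi_i(\omega_i))$ has conditional expectation at most $1/e$ given those pairs. Moreover $w_i\le w_{i-1}$, where $w_0=1$, and $w_{i-1}$ is determined by those pairs. Therefore
$$\mathbb E_{\mathbb Q}\sum_iw_i\log(|\mathcal X|\pi_i(\omega_i))\ge-\frac1e\,\mathbb E_{\mathbb Q}\sum_iw_{i-1}\ge-\frac3e>-2 .$$
As $w_i$ is $\mathcal F_i$-measurable, taking expectations in (4) yields
$$\mathbb E_{\mathbb Q}\sum_iw_i\,\mathrm{KL}(\nu_i\,\|\,\mu^{\otimes L})\le2\log|\mathcal X|+\log\frac1p+2\le2L\Delta .$$
Relative entropy with respect to a product measure is at least the sum of the marginal relative entropies. Pinsker's inequality then gives $\mathrm{KL}(\nu_i\|\mu^{\otimes L})\ge2\sum_\ell\tau_{\ell i}^2$. ∎

We also use a standard fact. Let $\zeta_i$ be complex martingale differences with $|\zeta_i|\le2M$, and let $c_i\in\mathbb C^2$ be predictable with $\sum|c_i|^2\le2$. Then
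$$\mathbb E\exp\Big(c\,\Big|\sum_i\zeta_ic_i\Big|^2\Big)\le2.\tag{5}$$
This follows from the conditional Hoeffding lemma, applied to each of the four real coordinates.

## 3. A uniform law, and the proof of Theorem 1

Let $G$ be a standard complex Gaussian vector in $\mathbb C^2$. Call a polynomial *admissible* if it has degree at most two in $z$ and at most two in $\bar z$. Let $\mathcal G$ be the class of random vectors $Z\in\mathbb C^2$ such that $\mathbb EP(Z)=\mathbb EP(G)$ for all admissible $P$, and $\mathbb E|Z|^6\le C_1$. Here $C_1=C_1(M)$ is a sufficiently large constant.

In this section, *with high probability* means:

- for CDP, with probability at least $1-e^{-c'L}$ when $L\ge C'\log n$;
- for the Gaussian model, with probability at least $1-e^{-c'm}$ when $m\ge C'n$.

The constants $C',c'$ may depend on $M$ and on the parameters $\varepsilon,B,R$ below.

**Proposition 6.** *Let $\varepsilon>0$, and let $\varphi:\mathbb C^2\to\mathbb R$ satisfy $|\varphi(z)-\varphi(z')|\le B(1+|z|+|z'|)|z-z'|$. With high probability, every $U\in\mathbb C^{n\times2}$ with $U^*U=I$ satisfies*
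$$\langle\varphi(AU)\rangle\le\bar\varphi+\varepsilon,\qquad\bar\varphi:=\sup_{Z\in\mathcal G}\mathbb E\varphi(Z),$$
*where $\varphi$ is applied to each row.*

*Proof.* The Gaussian case is standard. For fixed $U$, the entries of $\varphi(AU)$ are independent and subexponential with mean $\mathbb E\varphi(G)$. Apply Bernstein's inequality on a $\delta$-net of at most $(3/\delta)^{4n}$ isometries. Extend to all $U$ using $\|A\|\le C\sqrt m$ and Cauchy–Schwarz.

Now consider CDP. Parseval's identity gives $\|Ax\|_{L^2}\le M\|x\|$, so rounding $U$ changes $\langle\varphi(AU)\rangle$ by at most $CB\delta$. For small $\delta$ it therefore suffices to bound the probability $p$ of
$$\mathcal B=\{\text{some }U\in\mathcal U_\delta\text{ has }U^*U\succeq(1-4\delta)I\text{ and }\langle\varphi(AU)\rangle>\bar\varphi+\varepsilon/2\}.$$
Assume $p>0$. On $\mathcal B$, let $U$ be the first such matrix in a fixed enumeration. We use the notation of Section 2 and work under $\mathbb Q$.

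*Coupling.* At step $i$, conditionally on $\mathcal F_i$, use a maximal coupling to replace each $\xi_{\ell i}$ by a variable $\xi'_{\ell i}$ of law $\mu$. Implement the coupling with fresh auxiliary randomness independent of the masks. Let $\mathcal F_i'$ be $\mathcal F_i$ enlarged by the auxiliary randomness of the earlier steps. This enlargement does not change the conditional law of $\xi_i$. Thus
$$\operatorname{Law}(\xi'_{\ell i}\mid\mathcal F_i')=\mu,\qquad\mathbb Q(\xi'_{\ell i}\ne\xi_{\ell i}\mid\mathcal F_i')=\tau_{\ell i}.$$
Define $z'_{\ell k}$ by (3) with $\xi'$ in place of $\xi$. By Parseval, Cauchy–Schwarz and Lemma 5,
$$\mathbb E\langle|z-z'|^2\rangle=\mathbb E\frac1L\sum_{\ell,i}w_i|\xi_{\ell i}-\xi'_{\ell i}|^2\le4M^2\,\mathbb E\frac1L\sum_{\ell,i}w_i\tau_{\ell i}\le4M^2\sqrt{2\Delta}.\tag{6}$$

Put $\Gamma_i=\sum_{j\le i}c_jc_j^*$. Since $\Gamma_n=\overline{U^*U}$, we have $(1-4\delta)I\preceq\Gamma_n\preceq I$. With $G$ independent of everything else, set
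$$Z_{\ell k}=z'_{\ell k}+(I-\Gamma_n)^{1/2}G,\qquad\text{so that}\qquad \mathbb E|Z_{\ell k}-z'_{\ell k}|^2\le8\delta.\tag{7}$$

*Each $Z_{\ell k}$ belongs to $\mathcal G$.* The coefficients $F_{kt_i}c_i$ are $\mathcal F_i'$-measurable, so (5) gives the sixth-moment bound.

For admissible $P$ and $\Sigma\succeq0$, put $P(z;\Sigma)=\mathbb EP(z+\Sigma^{1/2}G)$. This is again admissible in $z$. The moments $\mathbb E\,d^a\bar d^{\,b}$ with $a,b\le2$ equal those of a standard complex Gaussian. Hence, for fixed $z,c\in\mathbb C^2$,
$$\int P(z+\xi c;\Sigma)\,d\mu(\xi)=P(z;\Sigma+cc^*).$$
Let $y_i=\sum_{j\le i}F_{kt_j}\xi'_{\ell j}c_j$. Since $|F_{kt_i}|=1$,
$$\mathbb E\big[P(y_i;I-\Gamma_i)\mid\mathcal F_i'\big]=P(y_{i-1};I-\Gamma_{i-1}).$$
Iterating gives $\mathbb EP(Z_{\ell k})=P(0;I)=\mathbb EP(G)$.

*Conclusion.* We now have $\mathbb E\langle\varphi(Z)\rangle\le\bar\varphi$, whereas $\langle\varphi(z)\rangle>\bar\varphi+\varepsilon/2$ almost surely under $\mathbb Q$. By (6), (7) and Cauchy–Schwarz,
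$$\varepsilon/2\le CB(\Delta^{1/4}+\delta^{1/2}).$$
Fix $\delta$ small in terms of $\varepsilon,B,M$. Then $\Delta\ge c(\varepsilon/B)^4$, that is,
$$p\le81e\,n^3\delta^{-4}\exp\big(-c(\varepsilon/B)^4L\big).\qquad∎$$

For $\zeta\in\mathbb C$, write $[\zeta]_R=\zeta\min(1,R/|\zeta|)$. Call $A$ **$(\varepsilon,R)$-regular** if the following hold for all unit vectors $y,w$ and all Hermitian $H$ of rank at most two with $\|H\|_F=1$:
$$\big|\langle|Aw|^2\rangle-1\big|\le\varepsilon,\tag{R0}$$
$$\big|\langle|[Ay]_R|^2|Aw|^2\rangle-1-|y^*w|^2\big|\le\varepsilon,\tag{R1}$$
$$\big|\langle\overline{[Ay]_R}^{\,2}(Aw)^2\rangle-2(y^*w)^2\big|\le\varepsilon,\tag{R2}$$
$$\langle\min(|\mathcal A(H)|,R)^2\rangle\ge1+(\operatorname{tr}H)^2-\varepsilon.\tag{R3}$$

**Corollary 7.** *For each $\varepsilon\in(0,1)$ there is $R_0(\varepsilon)\ge2$ such that, for each $R\ge R_0(\varepsilon)$, in either model, $A$ is $(\varepsilon,R)$-regular with high probability.*

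*Proof.* For suitable isometries $U$, write $y=Ue_1$ and $w=U\beta$, or $H=U\operatorname{diag}(\lambda)U^*$. Here $\beta\in\mathbb C^2$ and $\lambda\in\mathbb R^2$ are unit vectors, and $y^*w=\beta_1$. Each average in (R0)–(R3) then has the form $\langle\varphi(AU)\rangle$.

Without truncation, the four functions $\varphi$ are admissible polynomials. Their expectations on $\mathcal G$ are
$$1,\qquad1+|\beta_1|^2,\qquad2\beta_1^2,\qquad1+(\lambda_1+\lambda_2)^2.$$
Truncation changes each function by at most $C|z|^6/R$. It therefore changes each expectation by at most $\varepsilon/8$ when $R$ is large.

The truncated functions satisfy the Lipschitz condition of Proposition 6 with $B=CR^2$. Apply that proposition with accuracy $\varepsilon/8$ to $\pm\operatorname{Re}\varphi$ and $\pm\operatorname{Im}\varphi$, for $\beta$ and $\lambda$ in finite nets. The functions are $CR^2|z|^2$-Lipschitz in $\beta$ and $\lambda$, and $\|A\|\le C\sqrt m$ with high probability. So nets whose size depends only on $\varepsilon,R,M$ suffice. ∎

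**Proof of Theorem 1.** We use the dual certificate argument of Candès and Li [CL]. Put $R_1=R_0(1/2)$, $\varepsilon=1/(42R_1)$ and $R=R_0(\varepsilon)$. Assume that $A$ is both $(1/2,R_1)$-regular and $(\varepsilon,R)$-regular.

By (R0) and the spectral theorem, $\|\mathcal A(H)\|_{L^1}\le2\|H\|_*$ for every Hermitian $H$. By (R3) and $\min(|s|,R_1)^2\le R_1|s|$, every Hermitian $H$ of rank at most two satisfies
$$\|H\|_*\le\sqrt2\|H\|_F\le3R_1\|\mathcal A(H)\|_{L^1}.$$

Now let $H=X-x_0x_0^*$. Choose a unit vector $y$ with $x_0\in\mathbb Cy$, and put $\Pi=I-yy^*$. Then $H_\perp=\Pi H\Pi\succeq0$, and $H-H_\perp$ has rank at most two. The two bounds above give
$$\|H\|_*\le7R_1\big(\|\mathcal A(H)\|_{L^1}+\operatorname{tr}H_\perp\big).$$
By (R0) and (R1), the matrix $W=m^{-1}\sum_j(2-|[a_j^*y]_R|^2)a_ja_j^*$ satisfies $\|W-\Pi\|\le3\varepsilon$. Hence
$$\operatorname{tr}H_\perp\le\operatorname{tr}(WH)+3\varepsilon\|H\|_*\le R^2\|\mathcal A(H)\|_{L^1}+3\varepsilon\|H\|_* .$$
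Since $21R_1\varepsilon=1/2$, we obtain $\|H\|_*\le14R_1(1+R^2)\|\mathcal A(H)\|_{L^1}$. ∎

## 4. The landscape for a fixed signal

By scaling we assume $\|x_0\|=1$ from now on. For a point $x$, put
$$u=Ax,\qquad v=Ax_0,\qquad s=|u|^2-|v|^2,\qquad S=\frac1m\sum_j(s_j-\eta_j)a_ja_j^* .$$
Then
$$\nabla f(x)=Sx,\qquad\nabla^2f(x)[w,w]=w^*Sw+2\big\langle(\operatorname{Re}(\bar u\,Aw))^2\big\rangle.\tag{8}$$
Let $\gamma=\|x\|^2$ and $\sigma=1-|x^*x_0|^2/\gamma$, with $\sigma=1$ if $x=0$. For $H=xx^*-x_0x_0^*$, define $\rho\ge0$ by
$$\rho^2=\|H\|_F^2+(\operatorname{tr}H)^2=2(\gamma-1)^2+2\gamma\sigma .$$
Minimizing over $\gamma$ shows that $\rho^2\ge2\sigma-\sigma^2/2\ge\frac32\sigma$. Condition (R3) implies
$$\|s\|_{L^2}^2\ge(1-\varepsilon)\rho^2.\tag{9}$$
Let $h=x_0$ if $\gamma<1/4$. Otherwise let $h$ be the orthogonal projection of $x_0$ onto $x^\perp$.

**Lemma 8.**

1. $\|h\|\le1$, $\ \|h\|^2\le\frac89\rho^2$, *and* $(1+\gamma)\|h\|^2\le2\rho^2$.
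2. $\gamma\|h\|^2-|x^*h|^2+\frac12|x_0^*h|^2\le\frac56\rho^2$.
3. $|Ah|^2\le10|v|^2+8s$ *entrywise.*
4. $\|s\|_{L^2}^2\le\|\eta\|_{L^2}\|s\|_{L^2}+7\rho\|\nabla f(x)\|-h^*Sh$.

*Proof.* We use the identity $\|s\|_{L^2}^2-\langle\eta s\rangle=x^*Sx-x_0^*Sx_0$.

If $\gamma<1/4$, then $(\gamma-1)^2\ge9/16$ and $\rho^2\ge9/8$. This gives parts 1 and 4. The left side of part 2 equals $\gamma\sigma+\frac12\le\frac12\rho^2$.

If $\gamma\ge1/4$, write $x_0=h+\kappa x$. Then $\|h\|^2=x_0^*h=\sigma$ and $|\kappa|^2=(1-\sigma)/\gamma\le4$. Parts 1 and 2 follow from $\sigma\le\frac23\rho^2$ and $\gamma\sigma\le\frac12\rho^2$. For part 4,
$$\begin{aligned}x^*Sx-x_0^*Sx_0+h^*Sh&=(1-|\kappa|^2)x^*Sx-2\operatorname{Re}(\kappa\,h^*Sx)\\&\le\big(2|\gamma-1|+2\sigma+4\sqrt\sigma\big)\|Sx\|\le7\rho\|Sx\|.\end{aligned}$$

In both cases $|Ah|^2\le2|v|^2+8|u|^2$, which is part 3. ∎

The next argument is in the spirit of McRae's deterministic analysis [Mc]. The nearly sharp constant in (9) makes overparameterization unnecessary.

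**Proposition 9.** *Suppose (R3) holds with $\varepsilon\le1/20$, and*
$$\langle|v|^2|Aw|^2\rangle\le2.05\,\|w\|^2\quad\text{for all }w.\tag{10}$$
*Then $A$ is $K$-benign at $x_0$ for an absolute constant $K$.*

*Proof.* Suppose $\nabla^2f(x)\succeq-0.05\,I$, and put $g=Ah$. Average (8) over $w=h$ and $w=\mathrm ih$, and substitute $|u|^2=(s-\eta)+|v|^2+\eta$. This gives
$$-0.05\|h\|^2\le h^*Sh+\langle|u|^2|g|^2\rangle=2h^*Sh+\langle(|v|^2+\eta)|g|^2\rangle .$$
Therefore
$$-h^*Sh\le1.05\|h\|^2+\tfrac12\|\eta\|_{L^2}\|g\|_{L^4}^2 .$$
By Lemma 8(1) and (9), $\|h\|^2\le0.94\|s\|_{L^2}^2$. By Lemma 8(3) and (10),
$$\|g\|_{L^4}^4\le10\langle|v|^2|g|^2\rangle+8\langle s|g|^2\rangle\le20\|s\|_{L^2}^2+8\|s\|_{L^2}\|g\|_{L^4}^2 .$$
Hence $\|g\|_{L^4}^2\le10\|s\|_{L^2}$. Lemma 8(4) now gives
$$0.01\,\|s\|_{L^2}^2\le\big(6\|\eta\|_{L^2}+8\|\nabla f(x)\|\big)\|s\|_{L^2}.$$
Together with (9), this proves (2). ∎

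**Proof of Theorem 2(a).** Let $\varepsilon=1/40$, and let $R\ge R_0(\varepsilon)$ be a large constant. Put $\beta=|v|^2-|[v]_R|^2=(|v|^2-R^2)_+$. By Corollary 7 and Proposition 9, it suffices to show that, with the stated probability,
$$\Big\|\frac1m\sum_j\beta_ja_ja_j^*\Big\|\le\varepsilon.\tag{11}$$
Indeed, (11) and (R1) imply (10).

Bounding $\beta$ by its maximum would lose a logarithm. Instead we dilate each mask. Let $\tilde d_\ell(t)$ be $(M^2-|d_\ell(t)|^2)^{1/2}$ times an independent random sign, and put
$$B_\ell=\frac1{M\sqrt n}\,F\,\big[\operatorname{diag}(d_\ell)\ \ \operatorname{diag}(\tilde d_\ell)\big]\in\mathbb C^{n\times2n},\qquad X_\ell=B_\ell^*\operatorname{diag}(\beta_{\ell k})_kB_\ell .$$
The $X_\ell$ are independent and positive semidefinite. The matrix in (11) is the upper left block of $M^2L^{-1}\sum_\ell X_\ell$. Since $B_\ell B_\ell^*=I$,
$$e^{\theta X_\ell}=I+B_\ell^*\operatorname{diag}(e^{\theta\beta_{\ell k}}-1)_kB_\ell .$$

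By (5), we can choose $\theta=\theta(M)>0$ with $\mathbb Ee^{2\theta|v_{\ell k}|^2}\le2$. Then $\mathbb E(e^{\theta\beta_{\ell k}}-1)^2\le2e^{-2\theta R^2}$.

For a unit vector $w\in\mathbb C^{2n}$, the variable $\sqrt n(B_\ell w)_k$ is a sum over $t$ of independent centered terms bounded by $(|w_t|^2+|w_{n+t}|^2)^{1/2}$. Its fourth absolute moment is therefore at most 3. Cauchy–Schwarz gives
$$\|\mathbb Ee^{\theta X_\ell}\|\le1+3e^{-\theta R^2}.$$

The Ahlswede–Winter inequality [AW] states that $\mathbb P(\lambda_{\max}(\sum X_\ell)\ge r)\le2ne^{-\theta r}\prod_\ell\|\mathbb Ee^{\theta X_\ell}\|$. Hence (11) fails with probability at most
$$2n\exp\big(-\theta\varepsilon L/M^2+3Le^{-\theta R^2}\big).$$
This is at most $e^{-cL}$ when $R$ is a large constant and $L\ge C\log n$. ∎

## 5. The landscape for all signals

Condition (10) fails for Gaussian measurements with $m=O(n)$, even for a fixed signal. The following deterministic result does not need it.

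**Proposition 10.** *There is an absolute constant $\varepsilon\in(0,1/2)$ with the following property. Let $C_0\ge1$, let $R$ be sufficiently large in terms of $C_0$, and let $N\ge n$. Assume that $\alpha=m/N$ is sufficiently large in terms of $C_0$ and $R$. Put $q=\lfloor R^2N^2/m\rfloor$. Suppose that $A$ is $(\varepsilon,R)$-regular and*
$$\|A_J\|^2\le C_0\big(N+|J|\log(em/|J|)\big)\quad\text{for all }J\neq\emptyset,\tag{S1}$$
$$\|n^{-1}A_JA_J^*-I\|\le\varepsilon\quad\text{whenever }1\le|J|\le3q.\tag{S2}$$
*Then $A$ is $K$-benign at every $x_0\ne0$, with $K=K(C_0)$.*

*Proof.* In this proof $C'$ denotes constants depending only on $C_0$. For $z\in\mathbb C^m$, let $T(z)$ index its $q$ entries of largest modulus. The case $q=0$ is allowed. Note that
$$\frac qm\le\frac{R^2}{\alpha^2}<\frac{q+1}m.$$

**Step 1: removing the largest rows.** By (S1), for every unit vector $w$, the $i$th largest entry of $|Aw|^2$ is at most
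$$\beta_i=C_0\big(N/i+\log(em/i)\big).$$
Since $\sum_{i>q}i^{-2}\le2/(q+1)$, for $0<\delta\le1$ we have
$$\frac1m\sum_{q<i\le\min(m,\,q+\delta m)}\beta_i^2\le\psi(\delta)^2:=C'\big(R^{-2}+\delta\log^2(e/\delta)\big).$$
Let $\zeta\ge0$ have at most $\delta m$ nonzero entries. Use (S2) on $T(Aw)$ and Cauchy–Schwarz on its complement. For unit $w$, this gives
$$\langle\zeta|Aw|^2\rangle\le\frac2\alpha\|\zeta\|_\infty+\psi(\delta)\|\zeta\|_{L^2}.\tag{12}$$

If $J\supset T(\eta)$, then $|\eta_j|\le\sqrt{m/(q+1)}\,\|\eta\|_{L^2}\le\alpha\|\eta\|_{L^2}$ for $j\notin J$. So (12) gives
$$\langle1_{J^c}|\eta||Aw|^2\rangle\le C'\|\eta\|_{L^2}.\tag{13}$$

Next let $y$ be a unit vector, and let $J\supset T(Ay)$ with $|J|\le3q$. Put
$$\zeta=\big|1_{J^c}(Ay)^2-[Ay]_R^2\big|=\big|1_{J^c}|Ay|^2-|[Ay]_R|^2\big| .$$
This vector vanishes outside $J\cup\{|Ay|>R\}$. By (R0), that set has at most $3q+2m/R^2\le3m/R^2$ elements when $\alpha$ is large. On $T(Ay)$ we have $\zeta\le R^2$, and elsewhere $\zeta\le|Ay|^2\le\beta_{q+1}$. Hence
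$$\|\zeta\|_\infty\le R^2+C_0\big(\alpha/R^2+\log(e\alpha^2)\big),\qquad\|\zeta\|_{L^2}\le\psi(1)+R^3/\alpha .$$
With these bounds and $\delta=3/R^2$, the right side of (12) has a limit at most $C'(\log R)/R$ as $\alpha\to\infty$. It is therefore at most $\varepsilon$ when first $R$ and then $\alpha$ are large. By (R1) and (R2), for all unit $w$,
$$\begin{aligned}\big|\langle1_{J^c}|Ay|^2|Aw|^2\rangle-1-|y^*w|^2\big|&\le2\varepsilon,\\ \big|\langle1_{J^c}\overline{Ay}^{\,2}(Aw)^2\rangle-2(y^*w)^2\big|&\le2\varepsilon.\end{aligned}\tag{14}$$

**Step 2: the Hessian in selected directions.** Let $\|x_0\|=1$, let $\eta$ be arbitrary, and suppose $\nabla^2f(x)\succeq-\varepsilon I$. Put
$$J=T(u)\cup T(v)\cup T(\eta),\qquad\theta=\varepsilon(1+\gamma)+C'\|\eta\|_{L^2},$$
with $C'$ as in (13). Split $S=S_J+S_{J^c}$ according to the rows. The constants in $O(\cdot)$ below are absolute. By (13) and (14), for every $w$,
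$$w^*S_{J^c}w=(\gamma-1)\|w\|^2+|x^*w|^2-|x_0^*w|^2+O(\theta)\|w\|^2.\tag{15}$$
Since $2(\operatorname{Re}z)^2=|z|^2+\operatorname{Re}(z^2)$, (14) also gives
$$2\big\langle1_{J^c}(\operatorname{Re}(\bar u\,Aw))^2\big\rangle=\gamma\|w\|^2+|x^*w|^2+2\operatorname{Re}\big((x^*w)^2\big)+O(\theta)\|w\|^2 .$$
Suppose that $\operatorname{Re}(\bar u_j(Aw)_j)=0$ for all $j\in J$. Then (8) and the last two displays give
$$w^*S_Jw+(2\gamma-1)\|w\|^2+4(\operatorname{Re}x^*w)^2\ge|x_0^*w|^2-O(\theta)\|w\|^2.\tag{16}$$

**Step 3: rotating the phases.** Form an $n\times n$ matrix $\Psi$ as follows. Its first rows are $n^{-1/2}a_j^*$ for $j\in J$; these are linearly independent by (S2). Its remaining rows are an orthonormal basis of their orthogonal complement. Multiply each row by a unimodular scalar so that $\Psi x$ is real. Since $\Psi$ is square, (S2) gives
$$\|\Psi^*\Psi-I\|=\|\Psi\Psi^*-I\|\le\varepsilon .$$

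If $\Psi w$ is purely imaginary, then $\operatorname{Re}(\bar u_j(Aw)_j)=0$ on $J$, and $|\operatorname{Re}x^*w|\le\varepsilon\sqrt\gamma\|w\|$. So (16) holds for $w$, and the term $4(\operatorname{Re}x^*w)^2$ is absorbed in the error. Apply this to
$$w_1=\Psi^{-1}(\mathrm i\operatorname{Re}\Psi h),\qquad w_2=\Psi^{-1}(\mathrm i\operatorname{Im}\Psi h).$$
These vectors have three properties.

- $w_1^*S_Jw_1+w_2^*S_Jw_2=h^*S_Jh$, because $|a_j^*w_1|^2+|a_j^*w_2|^2=|a_j^*h|^2$ for $j\in J$. This identity is exact, so the size of $S_J$ is irrelevant.
- $\|w_1\|^2+\|w_2\|^2=(1+O(\varepsilon))\|h\|^2$.
- $|x_0^*w_1|^2+|x_0^*w_2|^2\ge\frac12|x_0^*h|^2$, because $h=w_2-\mathrm iw_1$.

Adding the two instances of (16) yields
$$h^*S_Jh\ge-(2\gamma-1)\|h\|^2+\tfrac12|x_0^*h|^2-O(\theta)\|h\|^2 .$$
Add (15) with $w=h$, and use parts 1 and 2 of Lemma 8:
$$\begin{aligned}-h^*Sh&\le\gamma\|h\|^2-|x^*h|^2+\tfrac12|x_0^*h|^2+O(\theta)\|h\|^2\\&\le\big(\tfrac56+O(\varepsilon)\big)\rho^2+C'\|\eta\|_{L^2}\,\rho .\end{aligned}$$
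For a small absolute $\varepsilon$, (9) bounds the first term by $\frac9{10}\|s\|_{L^2}^2$. Lemma 8(4) then gives
$$\|s\|_{L^2}\le C'\big(\|\eta\|_{L^2}+\|\nabla f(x)\|\big).$$
By (9), this proves (2). ∎

**Proof of Theorem 3.** Apply Proposition 10 with $N=n$. Regularity follows from Corollary 7. We use the standard bounds [V, §§4.4, 4.6]. For fixed $J$ and $r>0$, each of
$$\|A_J\|\le C(\sqrt n+\sqrt{|J|}+r),\qquad\|n^{-1}A_JA_J^*-I\|\le C\max(\delta,\delta^2),\quad\delta=\frac{\sqrt{|J|}+r}{\sqrt n},$$
holds with probability at least $1-2e^{-r^2}$.

Take $r^2=n+2|J|\log(em/|J|)$ in the first bound. A union bound gives (S1), with an absolute $C_0$, outside probability $2e^{-n}$.

Now fix $R$. If $q=0$, then (S2) is vacuous. Otherwise,
$$\log\binom m{3q}\le\frac{3R^2n}{\alpha}\log(e\alpha^2),$$
which is an arbitrarily small multiple of $n$ when $\alpha$ is large. The second bound with $r=c\varepsilon\sqrt n$, and a union bound, give (S2) outside probability $2e^{-cn}$. ∎

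**Proof of Theorem 2(b).** We may assume $n\ge3$. Apply Proposition 10 with $N=n\log n$, so that $\alpha=L/\log n$. Regularity again follows from Corollary 7.

*Condition (S1).* Fix $r\in[m]$ and define the seminorm $\Theta(U)=\max_{|J|=r}\|A_JU\|_F$ on $\mathbb C^{n\times2}$. Since $\mathcal U_{1/4}$ is a $\frac12$-net of the operator-norm ball,
$$\max_{|J|=r}\|A_J\|\le2\max_{U\in\mathcal U_{1/4}}\Theta(U).$$
Suppose that $\mathcal B=\{\max_{\mathcal U_{1/4}}\Theta^2>\lambda\}$ has probability $p\ge1/(nr^2)$. Apply Section 2 with $U$ a maximizer.

Let $\hat\xi_{\ell i}=\mathbb E_{\mathbb Q}[\xi_{\ell i}\mid\mathcal F_i]$. Since $\mu$ is centered, $|\hat\xi_{\ell i}|\le2M\tau_{\ell i}$. Split (3) as $z=\hat z+\tilde z$, using $\hat\xi$ and $\xi-\hat\xi$ respectively. Parseval and Lemma 5 give
$$\mathbb E_{\mathbb Q}\sum_j|\hat z_j|^2\le4M^2m\Delta\le Cn\log(nr)\le C(n\log n+r).$$
Each $\tilde z_j$ satisfies (5). Two applications of Jensen's inequality give
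$$\mathbb E_{\mathbb Q}\max_{|J|=r}\frac cr\sum_{j\in J}|\tilde z_j|^2\le\log\Big(\frac1r\sum_{j=1}^m\mathbb E_{\mathbb Q}e^{c|\tilde z_j|^2}\Big)\le\log\frac{2m}r .$$
Thus $\lambda\le\mathbb E_{\mathbb Q}\Theta(U)^2\le C(N+r\log(em/r))$. For any larger $\lambda$, the event $\mathcal B$ has probability less than $1/(nr^2)$. Summing over $r$ proves (S1), with $C_0=C_0(M)$, outside probability $2/n$.

*Condition (S2).* Now fix $R=R(M)$. We may assume $q\ge1$. Then $m\le R^2N^2$, so $\log m\le C\log n$. Put $r=3q\le3R^2n\log^2n/L$; in particular $r\le n$.

The columns $Y_1,\dots,Y_n\in\mathbb C^m$ of $A$ are independent, have entries bounded by $M$, and satisfy $\mathbb E\sum_tY_tY_t^*=nI$. Let $\|\cdot\|_{(r)}$ denote the largest operator norm of an $r\times r$ principal submatrix. We must bound
$$D=\Big\|\frac1n\sum_tY_tY_t^*-I\Big\|_{(r)} .$$
The Rudelson–Vershynin lemma ([RV]; see [FR, Lemma 12.36]) states that, for fixed vectors $Y_t$ with entries bounded by $M$ and independent random signs $\epsilon_t$,
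$$\mathbb E\Big\|\sum_t\epsilon_tY_tY_t^*\Big\|_{(r)}\le CM\sqrt r\,\log(4r)\sqrt{\log(8m)\log(9n)}\ \Big\|\sum_tY_tY_t^*\Big\|_{(r)}^{1/2}.$$
Symmetrization therefore gives $\mathbb ED\le C\sqrt{\log^6n/L}\,\sqrt{1+\mathbb ED}$. So $\mathbb ED\le\varepsilon/2$ when $L\ge C\log^6n$.

Finally, $D$ is the supremum, over $r$-sparse unit vectors $z$ and both signs, of
$$\pm\frac1n\sum_t\big(|z^*Y_t|^2-\mathbb E|z^*Y_t|^2\big).$$
The summands are independent and bounded by $\kappa=M^2r/n$, and their total variance is at most $\kappa$. Talagrand's inequality, in the form of [KR], gives
$$\mathbb P(D\ge\mathbb ED+y)\le\exp\Big(-\frac{y^2}{2\kappa+4\kappa\,\mathbb ED+3\kappa y}\Big).$$
Hence $\mathbb P(D>\varepsilon)\le e^{-cn/r}\le1/n$. ∎

## 6. The real case

**Proof of Proposition 4.** All $o(1)$ terms are in probability. By [CSV, Lemma 3.2], with probability tending to one, $\|\mathcal A(H)\|_{L^1}\ge c\|H\|$ for all real symmetric $H$ of rank at most two. On this event $f$ is coercive, vanishes only at $\pm x_0$, and is at least a positive constant on $x_0^\perp$.

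As in [LWW], consider the row $a=a_{j_0}$ that maximizes $|v_j|$, and write $v_*=v_{j_0}$. Then $v_*^2=(2+o(1))\log n$. Conditionally on $v$, the components of the rows orthogonal to $x_0$ are independent standard Gaussian vectors in $x_0^\perp$. Let $a_\perp$ be this component of $a$, and set
$$x_1=x_0-2v_*\frac{a_\perp}{\|a_\perp\|^2},\qquad\delta^2=\|x_1-x_0\|^2=(4+o(1))\frac{v_*^2}n .$$
Then $a^{\mathsf T}x_1=-v_*$, so row $j_0$ contributes nothing to $f(x_1)$. For $j\ne j_0$, the variables $g_j=a_j^{\mathsf T}(x_1-x_0)/\delta$ are independent standard Gaussians, conditionally on $v$ and $a$. Since $\delta\to0$, the law of large numbers gives
$$4f(x_1)=\frac{\delta^2}m\sum_{j\ne j_0}g_j^2(2v_j+\delta g_j)^2=(16+o(1))\frac{v_*^2}n .$$
On the hyperplane $a^{\mathsf T}x=0$, row $j_0$ alone gives
$$4f(x)\ge\frac{v_*^4}m\ge(20+o(1))\frac{v_*^2}n .$$

The closed wedge $W=\{x:\ v_*a^{\mathsf T}x\le0,\ x_0^{\mathsf T}x\ge0\}$ contains $x_1$, and $f>f(x_1)$ on its boundary. Hence $f$ attains its minimum over $W$ at an interior point, which is a local minimizer. It is not a global minimizer, because $\pm x_0\notin W$. ∎

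## References

[AAV] A. Asadi, E. Abbe, S. Verdú, Chaining mutual information and tightening generalization bounds, NeurIPS 2018.

[AW] R. Ahlswede, A. Winter, Strong converse for identification via quantum channels, *IEEE Trans. Inform. Theory* 48 (2002).

[BCM] A. Bandeira, Y. Chen, D. Mixon, Phase retrieval from power spectra of masked signals, arXiv:1303.4458.

[Bo] N. Boumal, Nonconvex phase synchronization, *SIAM J. Optim.* 26 (2016).

[CHLW] J.-F. Cai, M. Huang, D. Li, Y. Wang, Nearly optimal bounds for the global geometric landscape of phase retrieval, *Inverse Problems* 39 (2023); arXiv:2204.09416.

[CJWX] J.-F. Cai, Z. Jin, T. Wu, R. Xia, Stable recovery and benign overparameterized landscapes for phase retrieval from coded diffraction patterns, arXiv:2609.30825.

[CL] E. Candès, X. Li, Solving quadratic equations via PhaseLift when there are about as many equations as unknowns, *Found. Comput. Math.* 14 (2014).

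[CLS] E. Candès, X. Li, M. Soltanolkotabi, Phase retrieval from coded diffraction patterns, *Appl. Comput. Harmon. Anal.* 39 (2015).

[CN] Y. Cherapanamjeri, J. Nelson, Uniform approximations for randomized Hadamard transforms with applications, arXiv:2203.01599.

[CSV] E. Candès, T. Strohmer, V. Voroninski, PhaseLift: exact and stable signal recovery from magnitude measurements via convex programming, *Comm. Pure Appl. Math.* 66 (2013).

[FR] S. Foucart, H. Rauhut, *A Mathematical Introduction to Compressive Sensing*, Birkhäuser, 2013.

[GKK] D. Gross, F. Krahmer, R. Kueng, Improved recovery guarantees for phase retrieval from coded diffraction patterns, *Appl. Comput. Harmon. Anal.* 42 (2017).

[HL] G. Huang, S. Li, PhaseLift for coded diffraction patterns: optimal sampling rate, arXiv:2608.02450.

[HWZ] M. Huang, J. Wen, R. Zhang, Recovery performance of PhaseLift for phase retrieval from coded diffraction patterns, arXiv:2509.10300.

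[HX] M. Huang, Z. Xu, Performance bounds of the intensity-based estimators for noisy phase retrieval, arXiv preprint, 2020.

[KR] T. Klein, E. Rio, Concentration around the mean for maxima of empirical processes, *Ann. Probab.* 33 (2005).

[Le] J. Lee, I. Panageas, G. Piliouras, M. Simchowitz, M. Jordan, B. Recht, First-order methods almost always avoid saddle points, arXiv:1710.07406.

[LWW] K. Liu, Z. Wang, L. Wu, The local landscape of phase retrieval under limited samples, arXiv:2311.15221.

[Ma] K. Marton, A simple proof of the blowing-up lemma, *IEEE Trans. Inform. Theory* 32 (1986).

[Mc] A. McRae, Phase retrieval and matrix sensing via benign and overparametrized nonconvex optimization, arXiv:2505.02636.

[RV] M. Rudelson, R. Vershynin, On sparse reconstruction from Fourier and Gaussian measurements, *Comm. Pure Appl. Math.* 61 (2008).

[RZ] D. Russo, J. Zou, Controlling bias in adaptive data analysis using information theory, AISTATS 2016.

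[So] M. Soltanolkotabi, *Algorithms and Theory for Clustering and Nonconvex Quadratic Programming*, Ph.D. thesis, Stanford, 2014.

[SQW] J. Sun, Q. Qu, J. Wright, A geometric analysis of phase retrieval, *Found. Comput. Math.* 18 (2018).

[V] R. Vershynin, *High-Dimensional Probability*, Cambridge University Press, 2018.
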